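\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\M}{\operatorname{M}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\Hx}{\mathsf H}
\newcommand{\Fx}{\mathsf F}
\newcommand{\up}{\triangle}
\newcommand{\dn}{\triangledown}

\title{Ciucu's method of images and half hexagons with triangular gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We split defects off the axis of a symmetric region with a free boundary into even and odd parts, a step that resembles a device of Byun, Ciucu and Lee. This reduces the coupling function of a half hexagon with a free base to that of the full hexagon.

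We use this to prove the method of images for lozenge tilings with a free boundary. The correlation of finitely many triangular gaps, of arbitrary sizes, orientations and positions, obeys Coulomb's law for the gaps and their mirror images. Earlier results required gaps of even side on one line perpendicular to the boundary.

As a consequence we obtain Ciucu's electrostatic law in the bulk for every neutral collection of triangular gaps, and the exact constant that relates the two correlations.
\end{abstract}

\maketitle

\section{Introduction}

Ciucu's factorization theorem \cite{C1} splits the number of perfect matchings of a symmetric plane bipartite graph into contributions from its two halves. Byun, Ciucu and Lee \cite[Theorem 2.1(b)]{BCL} showed that such a splitting survives the removal of a boundary vertex $v$ lying off the axis. They restore the symmetry by joining $v$ and its mirror image $v'$ to a new vertex. Here we use reflection symmetry in one step of a study of gaps near a free boundary.

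Two lines of work concern us. The first is about gaps in the bulk, whose correlation was introduced by Fisher and Stephenson \cite{FS}. Ciucu conjectured \cite{C3} that gaps in a sea of lozenges interact like electric charges in the plane. He proved this for certain symmetric arrangements \cite{C2} and for triangles of even side \cite{C4}. Dub\'edat \cite{D} proved the corresponding law for monomers on the square lattice and on related isoradial graphs.

The second is about boundaries. Ciucu and Krattenthaler \cite{CK1} showed that a gap of side two is attracted by a free boundary as a charge is by a conductor. Gilmore treated the opposite orientation \cite{G1}, and collinear gaps of even side pointing away from the boundary \cite{G2}. Ciucu \cite{C5} treated a right angle with one free side, and conjectured a general law for domains with free and constrained boundaries. For a half-plane bounded by a free line, the prediction is the method of images: gaps of charges $q_j$ at points $z_j$ of the upper half-plane should have correlation asymptotically proportional to
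\begin{equation}\label{eE}
E=\prod_{i<j}\left|\frac{z_i-z_j}{z_i-\bar z_j}\right|^{q_iq_j/2}\ \prod_j|z_j-\bar z_j|^{-q_j^2/4}.
\end{equation}
As far as we know, this has remained open for gaps that are not on a common perpendicular to the boundary, and for any gap of odd side, even a single monomer. There are two obstacles. The exact formulas behind the known cases need the gaps to lie on the symmetry axis. Moreover, for odd gaps the correlation is a Pfaffian whose order grows with the distances.

In this paper we prove \eqref{eE} for all triangular gaps (Theorem \ref{tmain}). The first obstacle is removed in Section 2. We replace a defect at $v$ by the combinations $\delta_v\pm\delta_{v'}$, which, like the device of \cite{BCL}, pair $v$ with its mirror image. We show that after this replacement the free boundary can be unfolded exactly, so that the half hexagon becomes a full hexagon (Theorem \ref{tlimit}).

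Section 3 deals with the second obstacle. We slide one gap by one unit, and read off the change in the correlation from the near-perfect matchings of the intermediate region. Moving a singularity and analyzing a two-valued discrete holomorphic function near it is a strategy due to Dub\'edat \cite{D}, and to Chelkak, Hongler and Izyurov \cite{CHI} for the Ising model. We prove the estimates we need directly.

In Section 4 we deduce Coulomb's law in the bulk for neutral collections of triangular gaps (Theorem \ref{tbulk}), and an exact asymptotic form of the method of images (Theorem \ref{timage}). We do not treat the other domains covered by the conjecture in \cite{C5}, nor gaps that are not triangles.

\section{Two general results on half hexagons}

Draw the triangular lattice in $\mathbb C$ with one family of lines horizontal and a lattice point at $0$. A \emph{site} is a horizontal unit lattice segment. We write $s=(\tau,x)$ for the site with midpoint $z=x+i\tau\sqrt3/2$, and $\up s$, $\dn s$ for the unit triangles above and below it. Throughout, $f$ is a real function on up-pointing triangles and $g$ is one on down-pointing triangles. We regard both as functions of the site, and write $f(\tau)$ for the restriction of $f$ to row $\tau$. Set
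\[
(Tu)(x)=u(x+\tfrac12)+u(x-\tfrac12),\qquad (\partial u)(x)=u(x+\tfrac12)-u(x-\tfrac12).
\]
Let $K$ be the adjacency matrix between down-pointing and up-pointing triangles, with weight $-1$ across horizontal sides and $1$ across the others. Thus
\[
(Kf)(\tau)=Tf(\tau-1)-f(\tau),\qquad (K^tg)(\tau)=Tg(\tau+1)-g(\tau).
\]

For even $N$, let $\Hx_N$ be the regular hexagon of side $N$ centered at $0$, and let $\Fx_N$ be its upper half. The base of $\Fx_N$ is \emph{free}: lozenges may protrude halfway across it. Equivalently, any of the $2N$ \emph{base triangles} $\up(0,x)$ may stay unmatched. We write $\M$ for the number of tilings.

A \emph{gap} is a lattice triangle. Its \emph{charge} $q$ is its side-length, with the sign $+$ if it points up and $-$ if it points down. Because of forced lozenges, removing a gap is equivalent to removing only the $|q|$ unit triangles that rest on one of its sides; any of the three sides will do. We call such a row a \emph{hole}, and write $U$ for the union of the holes. Gaps are disjoint, do not meet the base, and stay fixed as $N\to\infty$.

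We attach to $\Fx_N$ a square linear system in the unknowns $\varphi=(f,g)$. Its equations are $-Kf=0$ at each down-pointing triangle, $K^tg=0$ at each up-pointing triangle not on the base, and
\begin{equation}\label{eB}
Tg(0)+\partial f(0)=0,\qquad\text{where } g(0):=Tg(1),
\end{equation}
at each lattice point of the base. The two ends of the base count as one point. In this \emph{closing equation}, the terms that come from the first base site are taken with the opposite sign. Let $\cL_N$ be the matrix of the system.

When holes are present, choose for each hole of odd charge a \emph{cut}, that is, a lattice path from one of its vertices down to an interior point of the base. Change the sign of each entry of $K$ that crosses the cut. In equation \eqref{eB} at the end of the cut, change the sign of the terms from the site on the left. Finally, replace the equation at each $v\in U$ by $\varphi(v)=0$. Call the resulting matrix $\cL_{N,U}$. It differs from $\cL_N$ in finitely many entries, which do not depend on $N$. We write $\cL$ and $\cL_U$ for the corresponding operators on the half-plane.

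Part (a) of our first result is a form of the Okada--Stembridge Pfaffian formula \cite{St}. Byun \cite{By} gave a closely related determinant for the square of the number of tilings with a free boundary.

\begin{thm}\label{tdet}
{\rm(a)} We have $|\det\cL_{N,U}|=2\M(\Fx_N\setminus U)^2$.

{\rm(b)} Let $U'$ be obtained from $U$ by sliding one hole a unit along its own row, so that $U\setminus U'=\{w\}$ and $U'\setminus U=\{w'\}$. If this hole is odd, start its cut at a vertex common to both positions. If $\M(\Fx_N\setminus U)\ne0$, then the solution of $\cL_{N,U}\varphi=\delta_w$ satisfies
\[
|\varphi(w')|=\M(\Fx_N\setminus U')/\M(\Fx_N\setminus U).
\]
\end{thm}

\begin{proof}
(a) We begin with different cuts. From the horizontal side of each triangle of $U$, draw a horizontal cut to the left side of $\Fx_N$. Let $K'$ be the resulting signed matrix, with $U$ deleted. For a set $Y$ of base triangles, let $K'_Y$ be obtained by deleting the other base triangles, and suppose it is square.

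The terms of $\det K'_Y$ correspond to families of non-intersecting paths of lozenges that descend through the sites. These start on the top side and at the up-pointing triangles of $U$. They end at the down-pointing triangles of $U$ and at $Y$. Without the cuts, a family would be counted, up to a fixed sign, with the sign of the permutation joining starting points to ending points. Sweeping the rows from top to bottom shows that this is, up to a fixed sign, $(-1)^p$. Here $p$ counts the pairs formed by a triangle of $U$ and a path that crosses its row to the left of it. The cuts contribute the same factor, again up to a fixed sign. Hence all terms of all the determinants $\det K'_Y$ have the same sign.

Number the base triangles $1,\dots,2N$ from left to right, and put $S_{ij}=(-1)^{i-j}\sgn(i-j)$. The number of unmatched base triangles has the parity of $|U|$. If it is odd, adjoin an auxiliary vertex numbered $0$, joined to the base triangles by the same formula. Extend $S$ by zero to the other up-pointing triangles, and set
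\[
\cK=\begin{pmatrix}S&K'^t\\-K'&0\end{pmatrix}.
\]
The principal Pfaffian of $S$ on a set $J$ is $\pm(-1)^{\sum_{j\in J}j}$, with a sign depending only on $|J|$. Expanding according to $Y$ therefore gives $|\Pf\cK|=\M(\Fx_N\setminus U)$.

We have $(Sf)_i+(Sf)_{i+1}=f_{i+1}-f_i$. So the sum of the rows $i$ and $i+1$ of $\cK$ is the left side of \eqref{eB}. If $|U|$ is even, row $2N$ minus row $1$ is the closing equation. If $|U|$ is odd, the sum of the rows $2N$ and $1$, combined with $\pm2$ times row $0$, is the closing equation without its sign change. In that case we also keep row $1$, which is then the only row containing the auxiliary unknown, and expand along the column of this unknown. In both cases these operations multiply $|\det\cK|$ by $2$.

It remains to move the cuts. This is done by changing the signs of the unknowns and equations in a set of triangles, which preserves $|\det|$. A cut may also be prolonged along sides of removed triangles, as these cross no edge. So the cuts of each hole can be made to coincide, and they cancel in pairs. Now swing each remaining cut from the left side to the base. This changes the sign of the first base triangle but not of the last, and so reverses the sign in the closing equation. The number of remaining cuts has the parity of $|U|$, so we arrive at $\cL_{N,U}$.

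(b) Stop the above argument after the cuts have been merged at the common vertex, and put $w$ back. We get a skew-symmetric matrix of odd order, from which deleting $w$ or $w'$ gives the matrix $\cK$ of $U$ or of $U'$. The signed Pfaffians of its maximal principal submatrices form a null vector $\varphi$, with $|\varphi(w)|=\M(\Fx_N\setminus U)$ and $|\varphi(w')|=\M(\Fx_N\setminus U')$. After the sign changes, $\varphi$ satisfies all equations of $\cL_{N,U}$ except $\varphi(w)=0$.
\end{proof}

Put $\theta_0=2\pi/3$ and $\lambda=2\cos(\theta/2)$, so that $Te^{i\theta x}=\lambda e^{i\theta x}$. We have $\lambda>1$ on $I^+=(-\theta_0,\theta_0)$, and $|\lambda|<1$ on $I^-=(\theta_0,2\pi-\theta_0)$. The coupling function of the plane is
\[
P(s,s')=\pm\frac1{2\pi}\int_{I^\pm}e^{i\theta(x-x')}\lambda^{\tau'-\tau}\,d\theta,
\]
with the upper sign if $\tau>\tau'$ and the lower sign otherwise. It satisfies $K^tP(\cdot,s')=\delta_{s'}$. Our second result finds its counterpart for the free boundary.

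\begin{thm}\label{tlimit}
As $N\to\infty$, each column of $\cL_N^{-1}$ converges pointwise to a function that is $O(1/|z|)$. For $\tau'\ge1$, the limit $\cL^{-1}$ has the entries $\cL^{-1}(\dn s,\up s')=P(s,s')$, $\cL^{-1}(\up s,\dn s')=-P(s',s)$, and
\begin{equation}\label{eanom}
\begin{aligned}
\cL^{-1}(\up s,\up s')&=-\frac{i}{2\pi}\int_{I^-}\cot\frac\theta2\;e^{i\theta(x-x')}\lambda^{\tau+\tau'}d\theta,\\
\cL^{-1}(\dn s,\dn s')&=\frac{i}{2\pi}\int_{I^+}\tan\frac\theta2\;e^{i\theta(x-x')}\lambda^{-\tau-\tau'}d\theta.
\end{aligned}
\end{equation}
\end{thm}

The proof uses the following theorem of Petrov, stated here in our notation, and two lemmas that will be needed again in Section 3.

\begin{thm}[Petrov {\cite[Sections 6 and 7]{P}}]\label{tpetrov}
Let $P_N$ be the inverse of the restriction of $K^t$ to $\Hx_N$. Then $P_N(s,s')\to P(s,s')$ as $N\to\infty$, for all fixed $s$ and $s'$.
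\end{thm}

Let $\Delta(y)=1+y+y^2$. For $2a\in\Z$, let $\Delta^a$ be the branch in the unit disc with $\Delta(0)^a=1$. On the unit circle $y=e^{i\theta}$ we have
\begin{equation}\label{ebranch}
y^{2a}\Delta(1/y)^a=\Delta(y)^a\ \text{ on } I^+,\qquad y^{2a}\Delta(1/y)^a=(-1)^{2a}\Delta(y)^a\ \text{ on } I^-.
\end{equation}
For $a\ge-\frac12$, $\pm\tau\ge0$ and $x\in\Z+a+\tau/2$, define
\[
h_a^\pm(\tau,x)=\pm\frac1{2\pi}\int_{I^\pm}e^{i(x-a)\theta}\Delta(e^{i\theta})^a\lambda^{-\tau}\,d\theta .
\]
Then $h_a^\pm(\tau)=Th_a^\pm(\tau+1)$, and the case $a=0$ gives $P$.

\begin{lemma}\label{lh}
{\rm(a)} On row $0$, the function $h_a^+-h_a^-$ is $0$ for $x>a$ and $1$ at $x=a$. The function $h_a^+-(-1)^{2a}h_a^-$ is $0$ for $x<-a$ and $1$ at $x=-a$.

{\rm(b)} With $\gamma_a=3^{a/2}\Gamma(a+1)/\pi$, and the plane slit along the negative real axis,
\[
h_a^\pm=\gamma_a\re\big(e^{-i\theta_0x}(-iz)^{-a-1}\big)+O(|z|^{-a-2}).
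\]
\end{lemma}

\begin{proof}
By \eqref{ebranch}, the two functions in (a) are the coefficients of $y^{a-x}$ in $\Delta(y)^a$ and in $y^{2a}\Delta(1/y)^a$.

For (b), push the contour slightly off the real axis, keeping its ends fixed, to the side given by the sign of $x$. At distance $k$ from the ends the integrand is then $O(k^ae^{-c|z|k})$, uniformly in the direction of $z$. Near $\theta_0$ we have $e^{-i\theta}\Delta(e^{i\theta})\sim\sqrt3(\theta_0-\theta)$ and $\log\lambda\sim\frac{\sqrt3}2(\theta_0-\theta)$. So this end contributes $\frac12\gamma_ae^{i\theta_0x}(i\bar z)^{-a-1}$, with relative error $O(1/|z|)$. The other end contributes the complex conjugate.
\end{proof}

\begin{lemma}\label{lreg}
Suppose that $K^tg=0$ for $|z-z_0|\le4r$, and that $|g|\le1$ for $2r\le|z-z_0|\le4r$, where $r$ is large. Then on $|z-z_0|\le r$ we have $g=\re(e^{-i\theta_0x}G)+O(1/r)$, with $G$ holomorphic and $|G|\le C$. The same holds for solutions of $Kf=0$, with $e^{i\theta_0x}$ in place of $e^{-i\theta_0x}$.
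\end{lemma}

\begin{proof}
Let $\chi$ be a smooth cutoff that falls from $1$ to $0$ inside the annulus. Then $\chi g=PK^t(\chi g)$. The function $K^t(\chi g)$ is $O(1/r)$ and is supported on $O(r^2)$ sites of the annulus. Now insert Lemma \ref{lh}(b) with $a=0$. For $f$, reflect in the real axis.
\end{proof}

Comparing two adjacent sites shows that $G$ is unique up to $O(1/r)$ on any smaller concentric disc. The lemma also shows that a solution of $K^tg=0$ on the whole plane that tends to $0$ at infinity must vanish.

Given $\varphi=(f,g)$ on the half-plane, define its \emph{unfolding} $\tilde g$ by
\[
\tilde g(\tau)=g(\tau),\qquad \tilde g(-1-\tau)=-\partial f(\tau)\qquad(\tau\ge0).
\]
By \eqref{eB}, if $\cL\varphi=0$ then $K^t\tilde g=0$ on the whole plane. Hence
\begin{equation}\label{euniq}
\cL\varphi=0\ \text{ and }\ \varphi\to0\text{ at infinity}\quad\Longrightarrow\quad\varphi=0 .
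\end{equation}
Since $T^2=4+\partial^2$, the function $f$ can be recovered from its unfolding: wherever $Kf=0$,
\begin{equation}\label{erec}
4f(\tau)=f(\tau+2)-\partial^2f(\tau).
\end{equation}

\begin{proof}[Proof of Theorem \ref{tlimit}]
Let $\cK$ be the skew-symmetric matrix from the proof of Theorem \ref{tdet}, with $U=\emptyset$. Let $v'$ denote the mirror image of $v$ in the vertical axis of $\Fx_N$. This reflection commutes with $K$ and anticommutes with $S$. So $\cK$ interchanges the orthogonal subspaces
\[
A=\{f\text{ odd},\ g\text{ even}\},\qquad B=\{f\text{ even},\ g\text{ odd}\}.
\]
Let $X(\cdot,v)=(f,g)\in A$ be the image under $\cK^{-1}$ of the projection $\frac12(\delta_v\pm\delta_{v'})$ of $\delta_v$ on $B$. By skew-symmetry,
\begin{equation}\label{eX}
\cK^{-1}(u,v)=X(u,v)-X(v,u).
\end{equation}

Write the equations for $X(\cdot,v)$ as $K^tg+Sf=\sigma$ and $Kf=\rho$, and set $g(0)=Tg(1)-\sigma(0)$. Then \eqref{eB} holds. The equations on the top row say that $Tf(N-1)=0$. Row $N-1$ has a site on the axis, where the odd function $f$ vanishes. Hence $f(N-1)=0$, that is, $\tilde g(-N)=0$. This is exactly the condition imposed by the bottom side of $\Hx_N$. Therefore $\tilde g$ solves the system of the \emph{full hexagon}, with right side $\sigma(\tau)$ on row $\tau\ge0$, zero on row $-1$, and $-\partial\rho(\tau)$ on row $-1-\tau$ for $\tau\ge1$. In other words, $\tilde g$ is a fixed combination of at most four columns of $P_N$.

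Since $f$ is odd, $f(\tau,x)$ is a fixed combination of the values of $\partial f(\tau)$ between the axis and $x$. By Theorem \ref{tpetrov}, $X(u,v)$ converges. For fixed $u$ the limit is $O(1/|v|)$, by Lemma \ref{lh}. For fixed $v$, the limits of $g$ and $\partial f$ are $O(1/|z|)$, and that of $f$ grows at most linearly. Iterating \eqref{erec} upwards then gives $f=O(1/|z|)$. By \eqref{eX}, the columns of $\cK^{-1}$ converge to functions that are $O(1/|z|)$.

The columns of $\cL_N^{-1}$ and $\cK^{-1}$ indexed by a triangle not on the base coincide. For the equation \eqref{eB} between the base triangles $i$ and $i+1$, the column of $\cL_N^{-1}$ is
\[
\tfrac12\cK^{-1}(\delta_i-S\delta_i)=\tfrac12\cK^{-1}(\delta_i-K\delta_i)-\tfrac12\delta_i ,
\]
so it has the same properties. Finally, the stated expressions solve the required equations, because $T$ and $\partial$ act on $e^{i\theta x}$ as $2\cos\frac\theta2$ and $2i\sin\frac\theta2$. They tend to $0$ at infinity as in Lemma \ref{lh}, so by \eqref{euniq} they are the limits.
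\end{proof}

{\it Remark $1$.} The splitting into $A$ and $B$ turns $\Pf\cK$ into the determinant of a single block. A reduction of this kind, for holes on the axis, underlies the factorization theorem of Ciucu and Krattenthaler \cite{CK2}. Formula \eqref{eX} is what allows defects anywhere.

\begin{cor}\label{climit}
Let $D=\cL_U-\cL$. The limit
\[
\omega_b(U)=\lim_{N\to\infty}\frac{\M(\Fx_N\setminus U)}{\M(\Fx_N)}
\]
exists, and $\omega_b(U)^2$ is the absolute value of the finite determinant $\det(I+D\cL^{-1})$. If $\omega_b(U)=0$, then $\cL_U\varphi=0$ has a non-zero solution that is $O(1/|z|)$. Otherwise each column of $\cL_{N,U}^{-1}$ converges to a function that is $O(1/|z|)$.
\end{cor}

\begin{proof}
The first claim follows from Theorems \ref{tdet}(a) and \ref{tlimit}. If the determinant vanishes, take a finitely supported $c\ne0$ with $c+D\cL^{-1}c=0$, and put $\varphi=\cL^{-1}c$. Otherwise use $\cL_{N,U}^{-1}=\cL_N^{-1}(I+D\cL_N^{-1})^{-1}$.
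\end{proof}

\section{Solution of the free boundary problem}

The quantity $\omega_b$ is the correlation defined in \cite{CK1}. Consider gaps of charges $q_1,\dots,q_k$ with centroids $z_1,\dots,z_k$. Let $Z$ be the set of the $2k$ points $z_j$ and $\bar z_j$, and let $R$ be the smallest distance between two of them.

\begin{thm}\label{tmain}
There are positive constants $c_q$, for $q\in\Z\setminus\{0\}$, such that as $R\to\infty$
\[
\omega_b=\prod_jc_{q_j}\ \prod_{i<j}\left|\frac{z_i-z_j}{z_i-\bar z_j}\right|^{q_iq_j/2}\ \prod_j|z_j-\bar z_j|^{-q_j^2/4}\ \big(1+O(R^{-3/4})\big).
\]
The implied constant depends only on the charges.
\end{thm}

{\it Remark $2$.} In particular, a monomer at distance $d$ from the free boundary has correlation asymptotic to a constant times $d^{-1/4}$. The case of one gap of charge $2$ is the law found in \cite{CK1}.

\medskip
The proof has three ingredients: a study of one hole in the plane, an estimate for solutions of $\cL_U$ in the presence of several holes, and the resulting formula for a unit move. From now on, constants depend only on the charges unless stated otherwise.

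\subsection{One hole in the plane}

We may rotate the lattice by multiples of $60^\circ$ in all local arguments.\footnote{Multiplying the values on row $\tau$ by $(-1)^\tau$ makes all weights of $K$ equal. The wave $(-1)^\tau e^{i\theta_0x}$ gains the same factor under each of the translations $1$, $e^{2\pi i/3}$, $e^{4\pi i/3}$. So a rotation by $120^\circ$ preserves the forms $\re(e^{i\theta_0x}F)$ and $\re(e^{-i\theta_0x}G)$ of Lemma \ref{lreg}, up to a constant factor in $F$ and $G$. A rotation by $180^\circ$ interchanges them.} So let a hole rest on row $0$, and let its cut, if any, run to the left along this row. Then $g$ splits into a part $h^+$ on the rows $\tau\ge0$ and a part $h^-$ on the rows $\tau\le0$, with $h^+(0)=Tg(1)$ and $h^-(0)=g(0)$. Both satisfy $h^\pm(\tau)=Th^\pm(\tau+1)$. The function $\tau\mapsto f(-\tau)$ splits in the same way.

Put $u=h^+(0)$ and $v=h^-(0)$. We say that the pair $h^\pm$ has \emph{type} $n\in\Z$ if there is an interval $J$ of $|n|$ sites such that
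\begin{itemize}
\item $u=v$ to the right of $J$, and $u=(-1)^nv$ to the left of $J$;
\item if $n>0$, then $u=v=0$ on $J$.
\end{itemize}
The equations on row $0$ say that at a hole of charge $q$, the function $f$ has type $q$ and $g$ has type $-q$. If the condition $\varphi(w)=0$ is dropped at an end triangle $w$ of the hole, then the one that had type $|q|$ still has type $|q|-2$.

\begin{lemma}\label{lliou}
A pair of type $n$ on the whole plane that is $O((1+|z|)^{n/2-1/4})$ vanishes identically.
\end{lemma}

\begin{proof}
Regard the Fourier series $\hat u$ and $\hat v$ as distributions on the circle. For even $\tau$, the operator $T^\tau$ multiplies Fourier series by $\lambda^\tau$. We have $u=T^\tau h^+(\tau)$ and $T^\tau v=h^-(-\tau)$, and $h^\pm$ grow at most polynomially. Letting $\tau\to\infty$ shows that $\hat u=0$ on $I^-$ and $\hat v=0$ on $I^+$. The Fourier series of every even row of $h^+$ vanishes on $I^-$ for the same reason, so $h^+$ is determined by $u$. It therefore suffices to show that $u=v=0$.

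Suppose $n\ge0$ is even. Then $u=v$, so $\hat u$ is supported on $\{\pm\theta_0\}$. Hence $u=\re(e^{i\theta_0x}p(x))$ with $p$ a polynomial of degree less than $n/2$. So $u$ satisfies the recurrence of order $n$ with characteristic polynomial $\Delta^{n/2}$. As it has $n$ consecutive zeros, it vanishes.

Suppose $n<0$ is even. Then $\hat u$ and $\hat v$ are of class $C^{|n|/2-1}$, so they vanish at $\pm\theta_0$ together with these derivatives. Thus the trigonometric polynomial $\hat u-\hat v$ has $|n|$ zeros, counted with multiplicity. It has only $|n|$ consecutive frequencies, so it is zero. Then $\hat u=\hat v$ is continuous and vanishes on both arcs.

Suppose $n$ is odd. After a translation, $u+v$ is supported on $x\ge0$ and $u-v$ on $x\le-n-1$. Define
\[
\Psi(y)=\Delta(y)^{n/2}\sum_x(u+v)(x)y^x\ \ (|y|<1),\qquad
\Psi(y)=y^n\Delta(1/y)^{n/2}\sum_x(u-v)(x)y^x\ \ (|y|>1).
\]
By \eqref{ebranch}, the two boundary values agree as distributions on $I^+$ and on $I^-$. So $\Psi$ is holomorphic except at $e^{\pm i\theta_0}$ (see \cite[Section 3.1]{H}), and $\Psi=O(1/y)$ at infinity. It is bounded by a power of $1/\big||y|-1\big|$, so the mean value inequality for $\log|\Psi|$ shows that these two points are at worst poles. Suppose they are poles of order $j\ge1$. Singularity analysis \cite[Chapter VI]{FlS} of $\Psi\Delta^{-n/2}$ then gives
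\[
(u+v)(x)=x^{n/2+j-1}\big(\re(ce^{i\theta_0x})+o(1)\big),\qquad c\ne0,
\]
contrary to the hypothesis. So $\Psi$ is entire, and hence zero.
\end{proof}

The next lemma computes the ratio of the values of $f$ at the two ends of a sliding hole.

\begin{lemma}\label{lratio}
Let $q\ge1$ and $a=q/2-1$, and center the coordinates so that row $0$ consists of the $x\in\Z+q/2$. Let $f^\pm$, defined for $\pm\tau\ge0$ and $|z|\le\ell/4$, satisfy $f^\pm(\tau+1)=Tf^\pm(\tau)$. On row $0$, suppose that $f^+=f^-$ for $x\ge q/2$, that $f^+=(-1)^qf^-$ for $x\le-q/2$, and that $f^\pm=0$ in between. Suppose also that for $\ell/7\le|z|\le\ell/5$,
\[
f^\pm=\re(e^{i\theta_0x}F)+O(|\alpha|\ell^{a-3/4}),\qquad F=\alpha(-iz)^a(1+\beta z+\cdots),
\]
where $\alpha\neq0$ and the last factor is holomorphic and $O(1)$ for $|z|<\ell/2$. Then
\[
|f^+(0,q/2)/f^+(0,-q/2)|=1+q\re\beta+O(\ell^{-7/4}).
\]
\end{lemma}

\begin{proof}
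Let $\chi$ be a smooth cutoff that falls from $1$ to $0$ inside the annulus. For a pair $h^\pm$ with $h^\pm(\tau)=Th^\pm(\tau+1)$, put $\Lambda(h)=\sum_x\chi\,(f^+h^+-f^-h^-)(0,x)$. Summation by parts in each half-plane gives
\[
\Lambda(h)=-\sum_{\tau,x,\pm}f(\tau,x)\,h(\tau+1,x\pm\tfrac12)\,\big[\chi(\tau+1,x\pm\tfrac12)-\chi(\tau,x)\big].
\]
Suppose that $h\approx\re(e^{-i\theta_0x}H)$ as in Lemma \ref{lh}(b), and insert the approximations of $f$ and $h$. The terms containing $e^{\pm2i\theta_0x}$ are smaller by a factor $1/\ell$ after summation along each row. The other terms form a Riemann sum for
\[
\re\Big(i\int FH\,\bar\partial\chi\,dA\Big)=\pi\im\operatorname{Res}_0(FH).
\]
The total error is $O(|\alpha|\ell^{a+1/4}\max|H|)$, the maximum being taken over the annulus.

Write $f_\pm=f^+(0,\pm q/2)$. By Lemma \ref{lh}(a), $\Lambda(h_a)=0$, while the translates $h_a(\tau,x\mp1)$ give $\Lambda=f_\pm$. The sum of these three functions is $h_{a+1}$. Computing the residues, we obtain
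\begin{align*}
0&=\pi\gamma_a\re\alpha+O(|\alpha|\ell^{-3/4}),\\
f_\pm&=\pi\gamma_a\re(\alpha e^{\pm i\theta_0})+O(|\alpha|\ell^{-3/4}),\\
f_++f_-&=-\pi\gamma_{a+1}\im(\alpha\beta)+O(|\alpha|\ell^{-7/4}).
\end{align*}
Thus $\alpha$ is purely imaginary up to a relative error $O(\ell^{-3/4})$. Since $\beta=O(1/\ell)$ and $\gamma_{a+1}=\frac{\sqrt3}2q\gamma_a$, it follows that $(f_++f_-)/f_-=-q\re\beta+O(\ell^{-7/4})$.
\end{proof}

\subsection{Several holes}

Let $\ell\ge R$ be the distance from $z_1$ to the nearest other point of $Z$, and let $w$ be an end triangle of the first hole.

\begin{lemma}\label{lest}
Suppose that $R$ is large enough and that $\varphi=(f,g)$ is $O(1/|z|)$.

{\rm(a)} If $\cL_U\varphi=0$, then $\varphi=0$.

{\rm(b)} Suppose that $\cL_U\varphi=\delta_w$. Let $\pm$ be the sign of $q_1$, and let $\varphi_1$ be $f$ if $q_1>0$ and $g$ if $q_1<0$. Then there is $b\ne0$ such that for $\ell/8\le|z-z_1|\le\ell/4$,
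\[
\varphi_1=\re(e^{\pm i\theta_0x}F)+O(|F|\ell^{-3/4}),\qquad F=\frac{b}{z-z_1}\prod_j\Big(\frac{z-z_j}{z-\bar z_j}\Big)^{\pm q_j/2},
\]
where $F$ changes sign across the cuts.
\end{lemma}

\begin{proof}
Put $\nu=0$ in case (a) and $\nu=1$ in case (b). Set $n(z_j)=-q_j$ and $n(\bar z_j)=q_j$. In case (b), lower $n$ by $2$ at the point $\zeta_0$, which is $\bar z_1$ if $q_1>0$ and $z_1$ if $q_1<0$. Then at the $j$th hole $g$ has type $n(z_j)$ and $f$ has type $n(\bar z_j)$. Also $\sum_\zeta n(\zeta)=-2\nu$. With $d=1+\operatorname{dist}(z,Z)$, define
\[
G_0=\prod_{\zeta\in Z}(z-\zeta)^{n(\zeta)/2},\qquad m=d^{-1/4}(\ell+|z-\zeta_0|)^\nu,\qquad W=m\prod_{\zeta\in Z}(1+|z-\zeta|)^{n(\zeta)/2}.
\]
Let $\|\varphi\|$ be the supremum of $|g|/W(z)$ and $|f|/W(\bar z)$. It is finite, because $W$ is of order $|z|^{-1/4}$ at infinity. Assume $\varphi\ne0$, and rescale it so that $\|\varphi\|=1$.

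\smallskip
{\it Step $1$: approximation away from the holes.} Locally the cuts can be removed by changing signs. So $\tilde g$ is a two-valued solution of $K^t\tilde g=0$ for $d\ge d_0$, with $d_0$ a constant. It changes sign around the same points as $G_0$, and $|\tilde g|\le CW$. Apply Lemma \ref{lreg} on discs whose radii are small fixed multiples of $d$. On overlaps the holomorphic approximations differ by $O(W/d)$. Gluing them with a partition of unity, and cutting off near $Z$, gives a smooth two-valued function $G$ with
\[
|G|\le CW,\qquad|\bar\partial G|\le CW/d^2,\qquad \tilde g=\re(e^{-i\theta_0x}G)+O(W/d).
\]
The quotient $\Phi=G/G_0$ is smooth and single-valued on $\mathbb C$, with $|\Phi|\le Cm$ and $|\bar\partial\Phi|\le Cm/d^2$.

We bound the Cauchy transform of $\bar\partial\Phi$ using $|z'-\zeta_0|\le|z-\zeta_0|+|z-z'|$ and $d(z')^{-9/4}\le\sum_\zeta(1+|z'-\zeta|)^{-9/4}$. This gives
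\[
\int\frac{m(z')\,dA(z')}{d(z')^2\,|z-z'|}\le C\,\frac{(\ell+|z-\zeta_0|)^\nu}{d}+C\nu\le Cm\,(d^{-3/4}+\nu\ell^{-3/4}),
\]
since $m\ge c\,\ell^{3/4}$ when $\nu=1$. The difference between $\Phi$ and this transform is entire and $O(m)$. So it is a constant $b_0$, and $b_0=0$ if $\nu=0$. Therefore, for $d\ge 2d_0$,
\begin{equation}\label{eapprox}
\big|\tilde g-\re(e^{-i\theta_0x}b_0G_0)\big|\le CW(d^{-3/4}+\nu\ell^{-3/4}).
\end{equation}

{\it Step $2$: where the norm is attained.} Suppose that $\nu=0$, or that $\nu=1$ and both $|b_0|\ell^{-3/4}$ and $1/\ell$ are small. In the latter case $|b_0G_0|\le C|b_0|\ell^{-3/4}W$. By \eqref{eapprox}, $|\tilde g|/W$ is then small wherever $d\ge d_1$, for a large constant $d_1$. By \eqref{erec}, also $|f|\le\frac34W(\bar z)$ there. So the supremum defining $\|\varphi\|$ is attained within a bounded distance of some $\zeta\in Z$.

\smallskip
{\it Step $3$: passing to the limit.} Suppose that the situation of Step 2 occurs along a sequence with $R\to\infty$. For $|z-\zeta|\le R/4$, the weight $W(z)$ is comparable to $W(\zeta)(1+|z-\zeta|)^{n(\ze)/2-1/4}$ with $n(\ze)=n(\zeta)$. Center the picture at the hole in question, and divide $g$ or $f$, whichever attains the norm, by $W(\zeta)$. A subsequence converges to a non-zero pair of type $n(\zeta)$, which contradicts Lemma \ref{lliou}.

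This proves (a). In case (b) it shows that $|b_0|\ge c\,\ell^{3/4}$ for large $R$. Where $|z-\zeta_0|$ lies between $\ell/20$ and $\ell/2$, the weight $W$ is of order $\ell^{3/4}|G_0|$. So \eqref{eapprox} has relative error $O(\ell^{-3/4})$ there, which is the claim if $q_1<0$.

If $q_1>0$, Lemma \ref{lreg} approximates $f$ locally by $\re(e^{i\theta_0x}F)$ for some holomorphic $F$, with relative error $O(1/\ell)$. Then $\partial f$ is approximated by $\re(i\sqrt3\,e^{i\theta_0x}F)$. Comparison with \eqref{eapprox} in the lower half-plane gives $i\sqrt3F(z)=-\overline{b_0G_0(\bar z)}$, up to relative error $O(\ell^{-3/4})$. This is the claim.
\end{proof}

\subsection{Moving one gap}

Recall the product $E$ from \eqref{eE}.

\begin{lemma}\label{lmove}
If $R$ is large enough, then $\omega_b>0$, and translating the first gap by a unit lattice vector changes $\log(\omega_b/E)$ by $O(\ell^{-7/4})$.
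\end{lemma}

\begin{proof}
Positivity follows from Corollary \ref{climit} and Lemma \ref{lest}(a).

Let $e$ be the unit vector. Represent the first gap by the hole along its side parallel to $e$, so that the translation slides this hole along its row. By Theorem \ref{tdet}(b) and Corollary \ref{climit}, the ratio of the two correlations is $|\varphi(w')/\varphi(w)|$, where $\cL_U\varphi=\delta_w$ and $\varphi=O(1/|z|)$.

Rotate the lattice so that the hole is horizontal and points up. By Lemma \ref{lest}(b), we may apply Lemma \ref{lratio} to $\varphi_1$, with $q=|q_1|$. (Moving the center by $O(1)$ affects only the error terms.) The ratio is therefore $1+q_1\re(e\beta_1)+O(\ell^{-7/4})$, where
\[
\beta_1=\sum_{j\ne1}\frac{q_j}2\Big(\frac1{z_1-z_j}-\frac1{z_1-\bar z_j}\Big)-\frac{q_1}{2(z_1-\bar z_1)}.
\]
But $q_1\re(e\beta_1)$ is the derivative of $\log E$ with respect to $z_1$ in the direction $e$, and the second derivatives are $O(\ell^{-2})$.
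\end{proof}

\begin{lemma}\label{lfar}
Fix $U$. Let $O_t$ be a gap of fixed charge whose centroid $z_t$ has bounded real part and imaginary part tending to infinity. Then $\omega_b(U\cup O_t)/\omega_b(O_t)\to\omega_b(U)$.
\end{lemma}

\begin{proof}
Let the cut of $O_t$, if any, follow a lattice line down to the base, so that it recedes from $U$. The square of the ratio is $|\det(I+D\cL_{O_t}^{-1})|$, where $D=\cL_U-\cL$, and $\cL_{O_t}^{-1}$ is the limit given by Corollary \ref{climit}. So it suffices to show that each column $\varphi_t=\cL_{O_t}^{-1}\delta$ converges pointwise to $\cL^{-1}\delta$.

Repeat Steps 1 and 2 of the proof of Lemma \ref{lest} with $\nu=0$, $Z=\{0,z_t,\bar z_t\}$ and $n(0)=0$. The constants now depend also on the position of the source $\delta$. For $|z|\le|z_t|/2$, the weight $W$ is comparable to $(1+|z|)^{-1/4}$. The norm $\|\varphi_t\|$ is attained within a bounded distance of $Z$. By Step 3, for large $t$ it is attained near $0$.

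If these norms were unbounded, a subsequence of $\varphi_t/\|\varphi_t\|$ would converge to a non-zero solution of $\cL\varphi=0$ that is $O(|z|^{-1/4})$, contrary to \eqref{euniq}. So they are bounded. Every limit point of $\varphi_t$ is then a solution of $\cL\varphi=\delta$ that tends to $0$ at infinity, and equals $\cL^{-1}\delta$ by \eqref{euniq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
Move a highest gap upwards, using the steps $e^{\pi i/3}$ and $e^{2\pi i/3}$ alternately. After $t$ steps, its distance from the other points of $Z$ is at least $c(R+t)$. By Lemma \ref{lmove}, $\log(\omega_b/E)$ converges as $t\to\infty$, and its limit differs from its initial value by
\[
\sum_{t\ge0}O\big((R+t)^{-7/4}\big)=O(R^{-3/4}).
\]

For $k=1$, call the limit $\log c_{q_1}$. It does not depend on the starting position, because a fixed horizontal shift at height $t$ costs only $O(t^{-7/4})$. This proves the theorem for one gap.

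For $k>1$, let $U$ consist of the gaps that stay fixed, and let $O_t$ be the moving gap, of charge $q$. We have $E(U\cup O_t)/(E(U)E(O_t))\to1$. By Lemma \ref{lfar}, the limit of $\omega_b/E$ is $c_q\,\omega_b(U)/E(U)$. The theorem follows by induction on $k$.
\end{proof}

\section{Hexagons with triangular gaps}

For gaps of total charge zero, the correlation in the bulk is
\[
\omega(U)=\lim_{N\to\infty}\frac{\M(\Hx_N\setminus U)}{\M(\Hx_N)}.
\]
The next result is the law conjectured in \cite{C3}, for neutral collections of triangles and for this definition of the correlation. It allows any number of odd gaps, in any position.

\begin{thm}\label{tbulk}
Suppose that $\sum_jq_j=0$, and let $R$ be the smallest distance between two of the $z_j$. Then, with the constants of Theorem \ref{tmain},
\[
\omega=\prod_jc_{q_j}\ \prod_{i<j}|z_i-z_j|^{q_iq_j/2}\ \big(1+O(R^{-3/4})\big).
\]
\end{thm}

\begin{proof}
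The number of odd holes is even, so their cuts can be merged and cancelled before they reach the base. Then $D=\cL_U-\cL$ involves none of the equations \eqref{eB}.

The sign argument in the proof of Theorem \ref{tdet} applies also to $\Hx_N$, with $S=0$. By Theorem \ref{tpetrov}, the limit $\omega(U)$ exists, and $\omega(U)^2=|\det(I+D\mathcal P)|$. Here $\mathcal P$ is given by the formulas for $\cL^{-1}$ in Theorem \ref{tlimit}, with the entries \eqref{eanom} replaced by $0$.

Now translate all the gaps upwards together. The entries \eqref{eanom} tend to $0$ by dominated convergence, and the other entries are translation invariant. So $\omega_b\to\omega(U)$. By neutrality, $E\to\prod_{i<j}|z_i-z_j|^{q_iq_j/2}$. It remains to apply Theorem \ref{tmain}.
\end{proof}

Our last result compares the two correlations directly.

\begin{thm}\label{timage}
Let $U$ be a collection of gaps in the upper half-plane, of total charge $Q$, and let $U^*$ be its mirror image in the free boundary. Then, with $R$ as in Theorem \ref{tmain},
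\[
\omega_b(U)=3^{-Q/4}\sqrt{\omega(U\cup U^*)}\ \big(1+O(R^{-3/4})\big).
\]
\end{thm}

\begin{proof}
Theorem \ref{tbulk} gives $\omega(U\cup U^*)=E^2\prod_jc_{q_j}c_{-q_j}\,(1+O(R^{-3/4}))$. By Theorem \ref{tmain}, it therefore suffices to show that $\kappa_q:=c_q/c_{-q}$ equals $3^{-q/2}$.

The hexagon is invariant under rotation by $180^\circ$, which reverses all charges. So Theorem \ref{tbulk} implies that $\prod_j\kappa_{q_j}=1$ whenever $\sum_jq_j=0$. Hence $\kappa_q=\kappa_1^{\,q}$.

A hole of charge $\pm2$ on row $\tau$ consists of two triangles and needs no cut. Its correlation is the absolute value of the entry \eqref{eanom} that joins them, namely
\[
\frac1{2\pi}\int_{I^-}(1+\cos\theta)\lambda^{2\tau}d\theta\sim\frac1{2\pi\sqrt3\,\tau}
\qquad\text{or}\qquad
\frac1{2\pi}\int_{I^+}(1-\cos\theta)\lambda^{-2\tau}d\theta\sim\frac3{2\pi\sqrt3\,\tau},
\]
respectively. Since $|z_1-\bar z_1|\sim\sqrt3\,\tau$, we get $c_2=1/(2\pi)$ and $c_{-2}=3/(2\pi)$. Thus $\kappa_1^2=\kappa_2=1/3$.
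\end{proof}

{\it Remark $3$.} Our argument determines every ratio $c_q/c_{-q}$, but it evaluates $c_q$ itself only for $q=\pm2$.

\begin{thebibliography}{99}

\bibitem{By} S. H. Byun, \emph{A reflection principle for nonintersecting paths and lozenge tilings with free boundaries}, arXiv:2508.12135.

\bibitem{BCL} S. H. Byun, M. Ciucu and Y.-L. Lee, \emph{Propp's benzels and Lai's nearly symmetric hexagons with holes}, arXiv:2406.18419.

\bibitem{CHI} D. Chelkak, C. Hongler and K. Izyurov, \emph{Conformal invariance of spin correlations in the planar Ising model}, Ann. of Math. 181 (2015), 1087--1138.

\bibitem{C1} M. Ciucu, \emph{Enumeration of perfect matchings in graphs with reflective symmetry}, J. Combin. Theory Ser. A 77 (1997), 67--97.

\bibitem{C2} M. Ciucu, \emph{A random tiling model for two dimensional electrostatics}, Mem. Amer. Math. Soc. 178 (2005), no. 839.

\bibitem{C3} M. Ciucu, \emph{Dimer packings with gaps and electrostatics}, Proc. Natl. Acad. Sci. USA 105 (2008), 2766--2772.

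\bibitem{C4} M. Ciucu, \emph{The scaling limit of the correlation of holes on the triangular lattice with periodic boundary conditions}, Mem. Amer. Math. Soc. 199 (2009), no. 935.

\bibitem{C5} M. Ciucu, \emph{Lozenge tilings with gaps in a $90^\circ$ wedge domain with mixed boundary conditions}, Comm. Math. Phys. 334 (2015), 507--532.

\bibitem{CK1} M. Ciucu and C. Krattenthaler, \emph{The interaction of a gap with a free boundary in a two dimensional dimer system}, Comm. Math. Phys. 302 (2011), 253--289.

\bibitem{CK2} M. Ciucu and C. Krattenthaler, \emph{A factorization theorem for lozenge tilings of a hexagon with triangular holes}, arXiv:1403.3323.

\bibitem{D} J. Dub\'edat, \emph{Dimers and families of Cauchy--Riemann operators I}, J. Amer. Math. Soc. 28 (2015), 1063--1167.

\bibitem{FS} M. E. Fisher and J. Stephenson, \emph{Statistical mechanics of dimers on a plane lattice. II. Dimer correlations and monomers}, Phys. Rev. 132 (1963), 1411--1431.

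\bibitem{FlS} P. Flajolet and R. Sedgewick, \emph{Analytic Combinatorics}, Cambridge University Press, 2009.

\bibitem{G1} T. Gilmore, \emph{Three interactions of holes in two dimensional dimer systems}, arXiv:1501.05772.

\bibitem{G2} T. Gilmore, \emph{Interactions between interleaving holes in a sea of unit rhombi}, preprint, 2016.

\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{P} L. Petrov, \emph{Asymptotics of random lozenge tilings via Gelfand--Tsetlin schemes}, Probab. Theory Related Fields 160 (2014), 429--487.

\bibitem{St} J. R. Stembridge, \emph{Nonintersecting paths, Pfaffians, and plane partitions}, Adv. Math. 83 (1990), 96--131.

\end{thebibliography}

\end{document}
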